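\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We show that a static relativistic star preceding the first turning point of the mass has least ADM mass among nearby maximal initial data with the same baryon number and bounded density. No symmetry is assumed, and the star need not be weakly relativistic. It follows that the star is nonlinearly stable for as long as the density and the isoperimetric constant of the maximal slices stay bounded. The same holds for isotropic steady states of the Einstein--Vlasov system. The proofs use level sets of harmonic functions on $3$-manifolds with boundary.
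\end{abstract}

\title{Sharp Mass Inequalities for Relativistic Stars without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The theory of relativistic stars began in 1939 with Tolman, Oppenheimer and Volkoff. In the 1960s, Zel'dovich and Harrison, Thorne, Wakano and Wheeler \cite{HTWW} proposed the \textit{turning point principle}. According to it, a static star is a local minimum of the mass at fixed baryon number, and is therefore stable, until the mass reaches its first maximum as a function of the central density. Static stars are indeed critical points of this variational problem, even among nonsymmetric configurations \cite{SS}. This paper addresses the question of whether they are true minima there, and whether nonlinear stability follows.

We first fix the matter model. An \textit{equation of state} is a function $P\in C^2(\R)$, vanishing on $(-\infty,0]$, which gives the pressure in terms of the logarithm $h$ of the specific enthalpy. The energy density and the baryon density are
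\[
\rho(h)=P'(h)-P(h),\qquad n(h)=e^{-h}P'(h).
\]
We assume that $\rho'>0$ on $(0,\infty)$, that $\rho$ is unbounded, and that $\rho'(h)/h^{q-1}$ has a finite positive limit as $h\to0^+$, for some $q\in(1,3)$. Examples are the ideal neutron gas and the polytropes with adiabatic index in $(\frac43,2)$. Define $\n$ by $\n(\rho(h))=n(h)$. Since $\n'(\rho(h))=e^{-h}$ for $h\geq0$, the function $\n\in C^1([0,\infty))$ is increasing and strictly concave, and
\begin{equation}\label{legendre}
\varrho+P(h)-e^h\n(\varrho)\geq0\qquad(\varrho\geq0,\ h\in\R),
\end{equation}
with equality exactly when $\varrho=\rho(h)$.

The static star with parameter $\kappa>0$ is the solution $m(r,\kappa)$, $h(r,\kappa)$ of
\begin{equation}\label{tov}
\partial_rm=4\pi r^2\rho(h),\qquad \partial_rh=-\frac{m+4\pi r^3P(h)}{r(r-2m)},\qquad m(0)=0,\quad h(0)=\kappa
\end{equation}
(see \cite{RR}). Its metric is $(1-2m/r)^{-1}dr^2+r^2g_{\mathbb S^2}$. It has \textit{finite radius} if $h$ vanishes at some $r$, and its total mass $M(\kappa)$ is then a $C^1$ function near $\kappa$. We say that $\kappa_*$ lies on the \textit{first branch} if, for every $\kappa\in(0,\kappa_*]$, the star has finite radius and $M'(\kappa)>0$. The linear and radial form of the principle is due to Had\v{z}i\'c and Lin, who built on \cite{HLR}. Under similar assumptions on the equation of state, their work gives in particular:

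\begin{thm}[\cite{HL}]\label{linear}
Stars on the first branch are spectrally stable under spherically symmetric perturbations.
\end{thm}

We shall neither linearise nor assume symmetry. A \textit{configuration} is a pair $(g,\varrho)$ with the following properties. First, $g$ is a $C^2$ metric on $\R^3$ with $g_{ij}-\delta_{ij}=O_2(|y|^{-\tau})$ for some $\tau>\frac12$, and its scalar curvature $R_g$ is integrable. Second, $\varrho\geq0$ is a nonzero continuous function of compact support, and
\[
R_g\geq16\pi\varrho .
\]
We write $\cM$ for the ADM mass of $g$ and $\cN=\int\n(\varrho)\,dv_g$ for the baryon number. A maximal slice of a solution of the Einstein--Euler system gives a configuration, and $R_g-16\pi\varrho$ then measures the kinetic energy of the fluid and of the gravitational field (see Corollary \ref{euler}).

Let $\cD_\Lambda$ be the set of configurations with $\varrho\leq\Lambda$, $\cN\leq\Lambda$ and
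\begin{equation}\label{iso}
\Vol_g(E)^{2/3}\leq\Lambda\Area_g(\partial E)\quad\text{for all bounded smooth }E\subset\R^3 .
\end{equation}
We give it the distance
\[
\dist\big((g,\varrho),(g',\varrho')\big)=\sup|g-g'|+\int|\varrho-\varrho'|\,dy .
\]
A star of finite radius with parameter $\kappa_*$ is written in isotropic coordinates as $(g_*,\varrho_*)$, where $g_*=\psi_*^4g_{\R^3}$. Its mass and baryon number are $M_*$ and $N_*$. Throughout, $\Lambda$ is any constant large enough that the star lies in $\cD_{\Lambda/2}$.

Our first theorem is the variational form of the principle.

\begin{thm}\label{main1}
Let $(g_*,\varrho_*)$ be a static star of finite radius.
\begin{itemize}
\item[(i)] Suppose that $\kappa_*$ lies on the first branch. For every $\Lambda$ there is $\delta>0$ such that each $(g,\varrho)\in\cD_\Lambda$ within distance $\delta$ of the star and with $\cN\geq N_*$ satisfies
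\[
\cM\geq M_* .
\]
If equality holds, then $(g,\varrho)$ is isometric to $(g_*,\varrho_*)$.
\item[(ii)] If $M'(\kappa_*)<0$, there are configurations in $\cD_\Lambda$ arbitrarily near the star with $\cN>N_*$ and $\cM<M_*$.
\end{itemize}
\end{thm}

The mass does not control the metric uniformly, so stability must be measured in a weaker sense. We call $(g,\varrho)$ \textit{$\eps$-close} to the star if there are a smooth map $x\colon\R^3\to\R^3$ and a measurable set $Z$ such that $x$ is injective on $Z^c=\R^3\setminus Z$ and each of the quantities
\begin{gather*}
\Vol_g(Z),\qquad\Vol_{g_*}\big(\R^3\setminus x(Z^c)\big),\qquad\sup_{Z^c}|g-x^*g_*|_g,\\
\int_{\R^3}|\varrho-\varrho_*\circ x|\,dv_g,\qquad\int_{Z^c}(R_g-16\pi\varrho)\,dv_g
\end{gather*}
is at most $\eps$.

\begin{thm}\label{main2}
Suppose that $\kappa_*$ lies on the first branch. For every $\Lambda$ and $\eps>0$ there is $\delta>0$ with the following property. Let $(g_t,\varrho_t)$, $0\leq t<T\leq\infty$, be a continuous path in $\cD_\Lambda$ that starts within distance $\delta$ of the star. Assume that $\cM_t$ is continuous, and that $\cM_t\leq M_*+\delta$ and $\cN_t\geq N_*-\delta$ for all $t$. Then $(g_t,\varrho_t)$ is $\eps$-close to the star for all $t$.
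\end{thm}

For a moving fluid whose Lorentz factor relative to a slice is $\Gamma$, we define $\varrho$ by $\n(\varrho)=n\Gamma$, so that $\cN$ is the usual baryon number.

\begin{cor}\label{euler}
Suppose that $dP/d\rho\leq1$ and that $\kappa_*$ lies on the first branch. For every $\Lambda$ and $\eps>0$ there is $\delta>0$ with the following property. Consider a solution of the Einstein--Euler system on $[0,T)\times\R^3$ with asymptotically flat maximal slices $(g_t,K_t)$ and a fluid of compact support. Assume that $(g_t,\varrho_t)$ is continuous in $t$, that $\cM$ and $\cN$ are conserved, and that
\[
\dist\big((g_0,\varrho_0),(g_*,\varrho_*)\big)+|\cM-M_*|\leq\delta .
\]
Then, for as long as $\varrho_t\leq\Lambda$ and $g_t$ satisfies \eqref{iso}, the slices are $\eps$-close to the star and
\[
\int_{Z^c}\Big(|K_t|^2+8\pi(\rho+P)(\Gamma^2-1)\Big)dv_{g_t}\leq\eps .
\]
\end{cor}

\begin{remark}
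The stability statement is conditional in two ways. We do not prove that solutions or maximal foliations exist for all time. We also follow a solution only while it stays in $\cD_\Lambda$, although $\Lambda$ may be arbitrarily large. Some restriction of the second kind is to be expected, because a perturbation of very small energy can presumably create a small black hole that then absorbs the star. We neither prove nor use this.
\end{remark}

For Newtonian stars, nonlinear stability conditional on existence was proved by Rein \cite{Rein}, and up to the turning point by Lin, Wang and Zhu \cite{LWZ}. In general relativity, the stability results we know of concern linearised equations, as do Theorem \ref{linear} and the criteria for nonradial modes in \cite{DI}. To our knowledge, Theorems \ref{main1}(i) and \ref{main2} are new even for stars of small mass.

We use the method of Stern \cite{Stern} and Bray--Stern \cite{BS}, also used by Longa \cite{Longa} for systolic inequalities. Each component of a level set of a harmonic function carries positive flux, so it is homologically nontrivial. The Bochner and Gauss--Bonnet formulas then relate scalar curvature to the mean curvature of the boundary. We apply this after removing the matter by a conformal change, and obtain an isoperimetric inequality whose error is the remaining mass, with the sharp coefficient. The main new step is a symmetrisation based on this inequality. It replaces a configuration by a spherical one of the same ADM mass, in which the remaining mass has been turned into additional baryons at the centre.

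Several ingredients come from other work. The monotone quantity in Proposition \ref{willmore} is that of Agostiniani, Mazzieri and Oronzio \cite{AMO}, and the inequality itself follows from Miao's \cite{Miao}. Proposition \ref{isomass} is a form of Huisken's isoperimetric mass inequality. Jauregui and Lee \cite{JL} proved a version without interior horizons by geometric flows, and our use of the isoperimetric profile follows \cite{Bray,CESY}. The symmetrisation adapts Talenti's \cite{Talenti}, and the set $Z$ is constructed as in Dong and Song \cite{DS}. A conformal change and the positive mass theorem also underlie the proof that static stars are spherical \cite{MuA}.

Our last result concerns collisionless matter, whose nonlinear stability is discussed as an open problem in \cite{ReinReview}. An earlier variational approach in spherical symmetry \cite{Wol} was found to contain errors \cite{AK}. Let $\Theta(\eta)=\eta_+^k$ with $0<k<\frac32$ (polytropes), or $\Theta(\eta)=(e^\eta-1)_+$ (the King model). Write $\langle p\rangle=\sqrt{1+|p|^2}$. The isotropic steady states
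\[
f_*(y,|p|)=\Theta\big(1-e^{-h_*(y)}\langle p\rangle\big)
\]
of the Einstein--Vlasov system solve \eqref{tov} for an equation of state determined by $\Theta$. This equation of state, and the function $\varrho$ attached to a distribution $f$, are given in the proof.

\begin{cor}\label{vlasov}
Let $(g_*,f_*)$ be such a steady state on the first branch. For every large $\Lambda$ and every $\eps>0$ there is $\delta>0$ with the following property. Consider a classical solution of the Einstein--Vlasov system on $[0,T)\times\R^3$ with asymptotically flat maximal slices, with $g_t$ continuous in the uniform norm, and with conserved ADM mass. Assume that $f_0$ is supported in $\{|y|+|p|\leq\Lambda\}$ and that
\[
\sup|g_0-g_*|+\sup|f_0-f_*|+|\cM-M_*|\leq\delta .
\]
Then, for as long as the energy density is at most $\Lambda$ and $g_t$ satisfies \eqref{iso}, the slices are $\eps$-close to the steady state and
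\[
\iint\big|f_t(y,p)-f_*(x(y),|p|)\big|\,dp\,dv_{g_t}\leq\eps .
\]
\end{cor}

\section{Proofs of the Theorems}

We call a metric on $\R^3$ \textit{harmonically flat} if it is smooth, has nonnegative scalar curvature, and equals $U^4g_{\R^3}$ near infinity, where $U$ is a Euclidean harmonic function tending to $1$.

We use the standard density theorem (see \cite[Chapter 3]{Lee}). Let $\gamma-g_{\R^3}\in W^{2,p}_{-\tau}$, with $p>3$ and $\tau>\frac12$, and let $R_\gamma\geq0$ be integrable. Then $\gamma$ is a uniform limit of harmonically flat metrics whose masses converge to that of $\gamma$ and whose scalar curvatures converge to $R_\gamma$ in $L^1$. One obtains them by cutting off and mollifying $\gamma$, and then correcting the scalar curvature conformally.

The letters $c,C$ denote positive constants that depend only on $\Lambda$, the equation of state and the star.

\begin{prop}\label{willmore}
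Let $\gamma$ be harmonically flat with mass $a$. Let $K\subset\R^3$ be a compact, connected, smooth domain with connected complement. Then
\[
\frac1{16\pi}\int_{\partial K}H^2\geq1-\frac{2a}{\capa(K)} .
\]
Here $\capa(K)=\frac1{4\pi}\int|\nabla u|^2$, where $u$ is harmonic outside $K$, equals $1$ on $\partial K$, and tends to $0$ at infinity.
\end{prop}

\begin{proof}
Put $\omega=|\nabla u|$ and $\nu=-\nabla u/\omega$. The flux of $\nabla u$ through a component of a regular level set $\Sigma_t=\{u=t\}$ is nonzero, so that component encloses $K$. Two components would be nested, and $u$ would be constant between them. Hence $\Sigma_t$ is connected and $\chi(\Sigma_t)\leq2$.

Where $\omega>0$, the Bochner formula and the Gauss equation give Stern's identity
\[
\Delta\omega=\frac{|\Hess u|^2}{2\omega}+\frac\omega2(R_\gamma-R_{\Sigma_t}).
\]
With $H=\Div\nu$, harmonicity gives $\partial_\nu\omega=-H\omega$ and $|\Hess u|^2\geq\frac32H^2\omega^2$. So the vector field $X=u^{-2}\nabla\omega-u^{-3}\omega\nabla u$ satisfies
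\[
\Div X\geq\frac{\omega}{u^2}\left[\frac34\Big(H-\frac{2\omega}u\Big)^2-\frac12R_{\Sigma_t}\right],\qquad
\langle X,\nu\rangle=\frac{\omega^2}{u^3}-\frac{H\omega}{u^2}.
\]
To deal with critical points, replace $\omega$ by $\sqrt{\omega^2+\epsilon}$ in the definition of $X$. By the Bochner formula, the divergence of the new field on $\{t\leq u\leq1\}$ is bounded below by a constant independent of $\epsilon\in(0,1)$, and it is nonnegative where $\omega=0$. Let $\epsilon\to0$. Fatou's lemma, the coarea formula, and the theorems of Sard and Gauss--Bonnet give, for small $t$,
\begin{equation}\label{flux}
\int_{\Sigma_t}\langle X,\nu\rangle-\int_{\partial K}(\omega^2-H\omega)\geq-\int_t^1\frac{2\pi\chi(\Sigma_\theta)}{\theta^2}\,d\theta\geq4\pi-\frac{4\pi}t .
\end{equation}

Let $\mathfrak c=\capa(K)$. Near infinity $Uu$ is a Euclidean harmonic function. After a translation, $Uu=\mathfrak c|y|^{-1}+O(|y|^{-3})$ and $U=1+\frac a2|y|^{-1}+O(|y|^{-2})$, and both expansions can be differentiated. Therefore
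\[
\int_{\Sigma_t}\omega^2=4\pi t^2-\frac{4\pi a}{\mathfrak c}t^3+O(t^4),\qquad
\int_{\Sigma_t}H\omega=8\pi t-\frac{12\pi a}{\mathfrak c}t^2+O(t^3).
\]
The first term in \eqref{flux} is thus $-4\pi/t+8\pi a/\mathfrak c+O(t)$. Let $t\to0$ and use $\omega^2-H\omega\geq-H^2/4$.
\end{proof}

\begin{prop}\label{isomass}
Let $\gamma$ be as in the density theorem, with mass $a$, and suppose that it satisfies \eqref{iso}. If $E$ is a bounded smooth set with $\Area(\partial E)=4\pi\zeta^2$, then
\begin{equation}\label{sharpiso}
\Vol(E)\leq\frac{4\pi}3\zeta^3+2\pi a\zeta^2+Ca^2\zeta .
\end{equation}
\end{prop}

\begin{proof}
We may assume that $\gamma$ is harmonically flat. By the positive mass theorem, $a\geq0$. Let $I(v)=4\pi\zeta(v)^2$ be the isoperimetric profile, and write $v=\frac{4\pi}3\sigma^3$. By \eqref{iso} and comparison with distant balls, $c\sigma\leq\zeta\leq\sigma$. We shall use the classical bound
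\begin{equation}\label{cap}
\frac1{\capa(K)}\leq4\pi\int_{\Vol(K)}^\infty\frac{dv}{I(v)^2}.
\end{equation}

The function $I$ is continuous. Its value at $v$ is attained by the disjoint union of a bounded smooth region $\Omega\subset(\R^3,\gamma)$ and a Euclidean ball, either of which may be empty, and whose boundaries have the same constant mean curvature $H$ (see \cite{RiRo,Nar} and \cite[Proposition 4.2]{EM}). Normal variations show that
\[
I(v')\leq I(v)+H(v'-v)+o(|v'-v|).
\]

If the ball is present, then $H^2I(v)\geq16\pi$. Otherwise, the volumes $v_i$ of the components of $\Omega$ satisfy $\sum v_i^{2/3}\leq\Lambda I(v)\leq Cv^{2/3}$, so the largest one satisfies $v_1\geq cv$. Let $K$ be the closure of that component, with its holes filled in. Proposition \ref{willmore} gives
\begin{equation}\label{Hbound}
H^2I(v)\geq16\pi\Big(1-\frac{2a}{\capa(K)}\Big),
\end{equation}
and $\capa(K)\geq c\sigma$ by \eqref{cap}.

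In both cases $H\neq0$ when $\sigma>C_1a$, for a suitable $C_1$. So $I$ has no local minimum in this range. Since $I\to\infty$, it is nondecreasing there, and $I'=H>0$ almost everywhere. Now
\[
\frac d{dv}\Big(\frac{4\pi}3\zeta^3\Big)=\Big(\frac{H^2I}{16\pi}\Big)^{1/2}\geq1-\frac{Ca}\sigma .
\]
Integration gives $\zeta\geq\sigma-Ca$, and this is trivially true for $\sigma\leq C_1a$ as well.

We use this to improve the bound on $\capa(K)$. Let $\sigma_1$ and $\sigma_2$ be the radii corresponding to the volumes $v_1$ and $v-v_1$. Since $I(v_1)+I(v-v_1)\leq I(v)$, we have $\sigma_1^2+\sigma_2^2-\sigma^2\leq Ca\sigma$. The left side is at least $c\sigma_2^2$, because $\sigma_1^3+\sigma_2^3=\sigma^3$ and $\sigma_1\geq c\sigma$. For $\sigma>C_1a$ it follows that $\sigma_1\geq\sigma-Ca$, and \eqref{cap} gives $1/\capa(K)\leq1/\sigma+Ca/\sigma^2$. By \eqref{Hbound},
\[
\frac d{dv}\Big(\frac{4\pi}3\zeta^3\Big)\geq1-\frac a\sigma-\frac{Ca^2}{\sigma^2}.
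\]
Hence $v\leq\frac{4\pi}3\zeta^3+2\pi a\sigma^2+Ca^2\sigma$, which again is trivial for $\sigma\leq C_1a$. Since $\sigma\leq\min(C\zeta,\zeta+Ca)$, this proves \eqref{sharpiso}.
\end{proof}

The next two lemmas treat the spherical problem. The usual contraction argument for the integrated form of \eqref{tov} shows that $m$ and $h$ are $C^1$ in $\kappa$, up to $r=0$. We have $\partial_\kappa h=1$ at $r=0$, and
\begin{equation}\label{mk}
\partial_\kappa m(r,\kappa)=\int_0^r4\pi \bar r^2\rho'(h)\,\partial_\kappa h\,d\bar r .
\end{equation}
Consequently, for each $\kappa_1$ there is $r_0>0$ such that
\begin{equation}\label{centre}
\partial_\kappa m>0\quad\text{on }(0,r_0]\times(0,\kappa_1].
\end{equation}

\begin{lem}\label{jacobi}
If $\kappa_*$ lies on the first branch, then $\partial_\kappa m(r,\kappa_*)>0$ for all $r>0$.
\end{lem}

\begin{proof}
Let $J$ be the set of $\kappa\in(0,\kappa_*]$ with this property. It is open, by \eqref{centre} and because $\partial_\kappa m=M'(\kappa)>0$ on and outside the surface of the star.

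At a limit point of $J$ we have $\partial_\kappa m\geq0$, so a zero at $r>0$ would be a double zero inside the star. By \eqref{mk}, $\partial_\kappa h$ would vanish there too. This contradicts uniqueness for the linearised system. So $J$ is closed.

It remains to see that $J$ contains all small $\kappa$. Rescale $h$, $r$ and $m$ by $\kappa$, $\kappa^{(1-q)/2}$ and $\kappa^{(3-q)/2}$. The system for the rescaled variables $\theta,\xi,\bar m$ is
\[
\bar m'=4\pi\xi^2\kappa^{-q}\rho(\kappa\theta),\qquad
\theta'=-\frac{\bar m+4\pi\xi^3\kappa^{-q}P(\kappa\theta)}{\xi(\xi-2\kappa\bar m)} .
\]
As $\kappa\to0$, we have $\kappa^{-q}\rho(\kappa\theta)\to c\theta_+^q$ and $\kappa^{-q}P(\kappa\theta)\to0$ in $C^1_{\rm loc}$. So the solutions, and their derivatives with respect to $\lambda=\theta(0)$, converge locally uniformly to those of the Lane--Emden system. The latter has solutions of finite radius, with mass functions $\lambda^{(3-q)/2}\bar m(\lambda^{(q-1)/2}\xi)$. The derivative at $\lambda=1$ is
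\[
\frac{3-q}2\bar m+\frac{q-1}2\xi\bar m'>0 .
\]
This gives positivity away from $\xi=0$, and \eqref{mk} gives it near $\xi=0$.
\end{proof}

From here until the proof of Theorem \ref{main1}(ii), $\kappa_*$ lies on the first branch. Put $m_*=m(\cdot,\kappa_*)$. For $\kappa$ near $\kappa_*$, let $\cB(M(\kappa))$ be the baryon number of the star with parameter $\kappa$. This defines a function $\cB$ near $M_*$, with $\cB(M_*)=N_*$.

\begin{lem}\label{radial}
The function $\cB$ is $C^1$ and $\cB'>0$. For each $\Lambda_1$ there is $\eta>0$ such that the following holds. If $\bar m(r)=\int_0^r4\pi \bar r^2\varrho\,d\bar r$, with $0\leq\varrho\leq\Lambda_1$ and $\sup|\bar m-m_*|\leq\eta$, then
\[
D[\varrho]:=\cB(\bar m(\infty))-\int_0^\infty\frac{4\pi r^2\n(\varrho)}{\sqrt{1-2\bar m/r}}\,dr\geq0 .
\]
If a sequence of such functions satisfies $D[\varrho_j]\to0$ and $\bar m_j(\infty)\to M_*$, then $\varrho_j\to\varrho_*$ in $L^1(r^2dr)$.
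\end{lem}

\begin{proof}
We use the static stars as a field of extremals, in the sense of Weierstrass. Choose $\kappa_1>\kappa_*$ with $\rho(\kappa_1)>2\Lambda_1$. Take $r_0$ as in \eqref{centre}, so small that $m(r,\kappa_1)>\frac{4\pi}3\Lambda_1r^3$ for $r\leq r_0$. By Lemma \ref{jacobi}, there is a small interval $J_*$ around $\kappa_*$ such that $\partial_\kappa m>0$ on
\[
\big((0,r_0]\times(0,\kappa_1]\big)\cup\big((0,\infty)\times J_*\big).
\]
So $(r,m)$ are $C^1$ coordinates on this set. If $\eta$ is small, their range contains the part of the graph of $\bar m$ where $\bar m>0$. The remaining part is an initial interval on which $\varrho=0$. We regard $h$ as a function of $(r,m)$, extended continuously by $0$ to $m=0$, $r\leq r_0$.

Let $b=\sqrt{1-2m/r}$ and $S(r,\kappa)=\int_0^r4\pi \bar r^2n(h)b^{-1}d\bar r$. By \eqref{tov},
\[
\partial_\kappa\Big(\frac{4\pi r^2n(h)}b\Big)
=\frac{4\pi r^2e^{-h}}b\Big(\rho'(h)\,\partial_\kappa h+\frac{P'(h)\,\partial_\kappa m}{rb^2}\Big)
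=\partial_r\Big(\frac{e^{-h}}b\,\partial_\kappa m\Big).
\]
Hence $\partial_\kappa S=e^{-h}b^{-1}\partial_\kappa m$, and so
\[
dS=\frac{e^{-h}}b\big(dm+4\pi r^2P(h)\,dr\big).
\]
Fix $r_1$ so large that $h\leq-c$ for $r\geq r_1$ and $\kappa\in J_*$. In that region $S=\cB(m)$, which proves the first assertion. Integrating $dS$ along the graph of $\bar m$, we find
\[
D[\varrho]=\int_0^\infty\frac{4\pi r^2e^{-h}}b\big(\varrho+P(h)-e^h\n(\varrho)\big)\,dr .
\]
This is nonnegative by \eqref{legendre}.

Now let $D[\varrho_j]\to0$. The bracket is continuous, vanishes only when $\varrho=\rho(h)$, and is at least $c\varrho$ for $r\geq r_1$. Hence
\[
\varrho_j-\rho\big(h(r,\bar m_j)\big)\to0\quad\text{in }L^1(r^2dr).
\]
Along a subsequence, $\bar m_j$ therefore converges uniformly to a solution of $m'=4\pi r^2\rho(h(r,m))$ that equals $M_*$ for $r\geq r_1$. The function $\kappa(r,m)$ is constant along such a solution while $m>0$. So the limit is $m_*$, and the lemma follows.
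\end{proof}

We now separate the matter from the rest of the gravitational field. Given $(g,\varrho)\in\cD_\Lambda$, let $\psi>1$ be the function such that $\varphi=1/\psi$ solves
\[
\Delta_g\varphi=2\pi\varrho\varphi,\qquad\varphi\to1\text{ at infinity}.
\]
Then $-\Delta_g\log\psi\leq2\pi\varrho$. Also $\varrho\leq\Lambda$ and $\int\varrho\,dv_g\leq C\cN\leq C$. The maximum estimate that follows from \eqref{iso} thus gives $\psi\leq C$. Put
\[
\gamma=\psi^{-4}g,\qquad s=\psi^5\varrho,\qquad\Phi(s,\psi)=\psi^6\n(s\psi^{-5}).
\]
The metric $\gamma$ has scalar curvature $\psi^4(R_g-16\pi\varrho)\geq0$, and it satisfies \eqref{iso} with $C$ in place of $\Lambda$. Let $a\geq0$ be its mass. The conformal transformation laws give
\begin{equation}\label{split}
-\Delta_\gamma\psi=2\pi s,\qquad\cM=a+\int s\,dv_\gamma,\qquad\cN=\int\Phi(s,\psi)\,dv_\gamma .
\end{equation}

Let $\psi^\downarrow(v)$ be the decreasing rearrangement of $\psi$ with respect to $dv_\gamma$. Choose a measure preserving map $\Pi\colon(\R^3,dv_\gamma)\to(0,\infty)$ with $\psi=\psi^\downarrow\circ\Pi$ almost everywhere, and set
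\[
F(v)=\int_{\{\Pi<v\}}s\,dv_\gamma,\qquad\bar s=F'.
\]
By \eqref{split}, $s$ vanishes almost everywhere on each level set of $\psi$. So $F$ does not depend on the choice of $\Pi$, and it is constant on the intervals where $\psi^\downarrow$ is constant. Note that $0\leq\bar s\leq C$ and $F(v)\leq C\min(v,1)$.

For the star, $\gamma$ is Euclidean and $\psi=\psi_*$ has negative radial derivative away from the origin. We write $s_*$ and $F_*$ for the corresponding functions, and we also regard radial functions on Euclidean space as functions of the enclosed volume $v$. Define
\[
d(g,\varrho)=a+\sup|F-F_*| .
\]

\begin{lem}\label{cont}
The map $(g,\varrho)\mapsto F$ is continuous from $\cD_\Lambda$ to $L^\infty(0,\infty)$.
\end{lem}

\begin{proof}
Let $(g_j,\varrho_j)\to(g,\varrho)$. The energy estimate and the Sobolev inequality give $\psi_j-\psi\to0$ in $L^6$. Hence $s_j\,dv_{\gamma_j}\to s\,dv_\gamma$ in $L^1$. For all but countably many $t>1$, the volume $v_j(t)$ of $\{\psi_j>t\}$ then tends to the volume $v(t)$ of $\{\psi>t\}$, and $F_j(v_j(t))\to F(v(t))$.

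The $F_j$ are monotone and uniformly Lipschitz, and $F$ is constant on the gaps in the closure of the set of these values $v(t)$. So $F_j\to F$ locally uniformly. Since $F_j(\infty)\to F(\infty)$, the convergence is uniform.
\end{proof}

The following symmetrisation is the central step.

\begin{prop}\label{sym}
There is $\delta_0>0$ such that every $(g,\varrho)\in\cD_\Lambda$ with $d(g,\varrho)\leq\delta_0$ satisfies
\[
\cN+ca\leq\cB(\cM).
\]
\end{prop}

\begin{proof}
We first replace $\gamma$ by a spherical metric of the same mass. Let $\ell=a^{1/4}$, and put
\[
\gamma_\sharp=\beta^{-2}dz^2+z^2g_{\mathbb S^2},\qquad\beta=\sqrt{1-2w/z},\qquad w=a\min(z/\ell,1)^3 .
\]
Its scalar curvature is $16\pi\vartheta$, where $\vartheta=\frac{3a}{4\pi\ell^3}\mathbf 1_{\{z<\ell\}}$. Thus $\vartheta\leq1$ and $a\leq\int\vartheta\,dv\leq2a$. If $a=0$, we let $\gamma_\sharp$ be Euclidean. We use the enclosed volume $v=\frac{4\pi}3\sigma^3$ as radial coordinate. Since $\beta^{-1}\geq1+w/z$,
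\[
v\geq\frac{4\pi}3z^3+2\pi a(z^2-\ell^2)_+ .
\]

Let $I(v)=4\pi\zeta^2$ be the isoperimetric profile of $\gamma$. Wherever $z>\zeta$, comparison with \eqref{sharpiso} gives
\[
\frac{4\pi}3(z^3-\zeta^3)\leq2\pi a\min(\zeta,\ell)^2+Ca^2\zeta .
\]
The sharp coefficient in \eqref{sharpiso} is what makes the leading terms cancel here. Since $\zeta\geq c\sigma$ and $z\leq\sigma$, we obtain for all $v$
\[
\frac1{I(v)^2}-\frac1{(4\pi z^2)^2}\leq\frac{Ca}{\sigma^5}\min\Big(1,\frac\ell\sigma\Big).
\]
Together with $F\leq C\min(\sigma^3,1)$, this gives
\begin{equation}\label{err}
e:=2\pi\int_0^\infty F\Big(\frac1{I^2}-\frac1{(4\pi z^2)^2}\Big)_+dv\leq Ca\ell|\log\ell|=o(a).
\end{equation}

Next we put the matter back. Define
\begin{equation}\label{Psi}
\Psi(v)=1+2\pi\int_v^\infty\frac F{(4\pi z^2)^2},
\end{equation}
so that $-\Delta_{\gamma_\sharp}\Psi=2\pi\bar s$ and $1\leq\Psi\leq C$. Let $v(t)=\Vol_\gamma\{\psi>t\}$. The flux of $-\nabla\psi$ out of $\{\psi>t\}$ is $2\pi F(v(t))$. As in \cite{Talenti}, the coarea formula and the Cauchy--Schwarz inequality give
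\[
I(v(t))^2\leq-2\pi F(v(t))\,v'(t)
\]
for almost every $t\in(1,\max\psi)$. Integrating and using \eqref{err}, we get
\begin{equation}\label{talenti}
\psi^\downarrow(v)-\psi^\downarrow(v')\leq\Psi(v)-\Psi(v')+e\qquad(0<v<v'\leq\infty).
\end{equation}
In particular, $\psi^\downarrow\leq\Psi+e$.

The spherical metric $g_\sharp=\Psi^4\gamma_\sharp$ has scalar curvature $16\pi\varrho_\sharp$, where
\[
\varrho_\sharp=\bar s\Psi^{-5}+\vartheta\Psi^{-4}\leq C .
\]
We compare its baryon number $\cN_\sharp=\int\Psi^6\n(\varrho_\sharp)\,dv$ with $\cN$ in three steps. First, $\Phi$ is concave in $s$, so Jensen's inequality gives
\[
D_1:=\int\Phi(\bar s,\psi^\downarrow)\,dv-\cN\geq0 .
\]
Second, $\partial_\psi\Phi=6\psi^5\n-5s\n'$, with $\n$ and $\n'$ evaluated at $s\psi^{-5}$. Since $t\n'(t)\leq\n(t)\leq t$, we have $cs\leq\partial_\psi\Phi\leq6s$ in the relevant bounded range. Hence
\[
\int\Phi(\bar s,\Psi)\,dv\geq\int\Phi(\bar s,\psi^\downarrow)\,dv+cD_2-Ce,\qquad D_2:=\int\bar s\,(\Psi-\psi^\downarrow)_+\,dv .
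\]
Third, $\n'\geq c$ in that range, so the term containing $\vartheta$ gives
\[
\cN_\sharp\geq\int\Phi(\bar s,\Psi)\,dv+ca .
\]

It remains to apply Lemma \ref{radial} to $g_\sharp$. Its area radius $r$, the derivative $b$ of $r$ with respect to arc length, and its mass function $\bar m=\frac r2(1-b^2)$ are
\begin{equation}\label{formulas}
r=\Psi^2z,\qquad b=\beta-\frac F{z\Psi},\qquad\bar m=\Psi^2w+\beta\Psi F-\frac{F^2}{2z}.
\end{equation}
In particular, $\bar m(\infty)=a+F(\infty)=\cM$.

Recall that $F\leq C\min(v,1)$. By \eqref{Psi} and \eqref{formulas}, the functions $\Psi$, $r/\sigma$, $b$ and $\bar m$ of $v$ converge uniformly to those of the star as $d\to0$. So for small $\delta_0$ we have $b\geq c$, and $r$ is a coordinate. As a function of $r$, $\bar m$ is uniformly close to $m_*$, and $d\bar m/dr=4\pi r^2\varrho_\sharp$. Lemma \ref{radial} now gives $\cN_\sharp=\cB(\cM)-D[\varrho_\sharp]$. By \eqref{err}, the term $Ce$ is absorbed when $\delta_0$ is small. We conclude that
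\begin{equation}\label{deficit}
\cN+ca+D_1+cD_2+D[\varrho_\sharp]\leq\cB(\cM),
\end{equation}
where all three deficits are nonnegative.
\end{proof}

To analyse near equality we need two known results. The first is again a level set formula.

\begin{thm}[Bray--Kazaras--Khuri--Stern \cite{BKKS}]\label{bkks}
Let $\gamma$ be a harmonically flat metric on $\R^3$ with mass $a$. If $x^i$ is a harmonic function asymptotic to the $i$th coordinate, then
\[
\int\Big(\frac{|\Hess x^i|^2}{|\nabla x^i|}+R_\gamma|\nabla x^i|\Big)dv_\gamma\leq16\pi a .
\]
\end{thm}

In \cite{BKKS} this is stated on an exterior region, whose role is to exclude compact components of level sets. On $\R^3$ the maximum principle excludes them, so the proof applies to the whole manifold.

\begin{thm}[Burchard--Guo \cite{BG}]\label{bg}
Let $W\in\dot H^1(\R^3)$ be a positive, radial, $C^1$ function with negative radial derivative away from the origin. Let $W_j\geq0$ be functions in $\dot H^1(\R^3)$ whose symmetric decreasing rearrangements converge to $W$ in $\dot H^1$. If $\|\nabla W_j\|_2\to\|\nabla W\|_2$, then suitable translates of $W_j$ converge to $W$ in $\dot H^1$.
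\end{thm}

\begin{prop}\label{compact}
Let $(g_j,\varrho_j)\in\cD_\Lambda$ satisfy $d\leq\delta_0$, $\limsup\cM_j\leq M_*$ and $\liminf\cN_j\geq N_*$. Then $d(g_j,\varrho_j)\to0$ and $\cN_j\to N_*$. Moreover, $(g_j,\varrho_j)$ is $\eps_j$-close to the star, with $\eps_j\to0$.
\end{prop}

\begin{proof}
It is enough to prove this along a subsequence. Since $\cB$ is strictly increasing, \eqref{deficit} shows that $\cM_j\to M_*$, that $\cN_j\to N_*$, and that $a_j$ and the three deficits tend to zero.

\textit{The symmetrised configurations.} By Lemma \ref{radial}, $\varrho_{\sharp,j}\to\varrho_*$ in $L^1(r^2dr)$. In particular, $F_j(\infty)-F_j(v_0)\to0$ for a fixed large $v_0$. So we may assume that $F_j$ converges uniformly.

By \eqref{Psi} and \eqref{formulas}, the limit defines a conformally flat spherical metric with mass function $m_*$. Its isotropic radius is determined by $dz/z=dr/(rb)$ and $z/r\to1$. Hence $\Psi_j\to\psi_*$ and $F_j\to F_*$ uniformly, and $d\to0$. Moreover,
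\[
\bar s_j=\Psi_j^5\varrho_{\sharp,j}-\vartheta_j\Psi_j\to s_*\quad\text{in }L^1(dv).
\]

\textit{The potential and the density.} By \eqref{talenti}, the function $\Psi_j-\psi_j^\downarrow$ is nonnegative and nonincreasing, up to errors that tend to zero. Since $D_2\to0$ and $s_*>0$ near $v=0$, it tends to zero uniformly on each interval $[v,\infty)$ with $v>0$. Near $v=0$ we use the monotonicity of $\psi_j^\downarrow$ and the bound $\psi_j^\downarrow\leq\Psi_j+e_j$. Thus $\psi_j^\downarrow\to\psi_*$ uniformly, and
\begin{equation}\label{energy}
\int|\nabla\psi_j|^2dv_{\gamma_j}=2\pi\int\bar s_j(\psi_j^\downarrow-1)\,dv\to\int_{\R^3}|\nabla\psi_*|^2 .
\end{equation}

The deficit $D_1$ is the integral, with respect to $dv_\gamma$, of the nonnegative function
\[
\Phi(\bar s\circ\Pi,\psi)+\partial_s\Phi(\bar s\circ\Pi,\psi)\,(s-\bar s\circ\Pi)-\Phi(s,\psi).
\]
By strict concavity, $s_j-\bar s_j\circ\Pi_j\to0$ in $L^1$ on $\{\Pi_j\leq v_0\}$. On the complement, both terms tend to zero in $L^1$. Write $\varrho_*=G(\psi_*)$, where $G$ is bounded, continuous and zero near $1$. We have shown that
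\begin{equation}\label{dens}
\int|\varrho_j-G(\psi_j)|\,dv_{\gamma_j}\to0 .
\end{equation}

\textit{Coordinates.} By the density theorem, there are harmonically flat metrics $\gamma_j'$ with masses $a_j'\to0$, such that $\sup|\gamma_j'-\gamma_j|_{\gamma_j}\to0$ and $\int|R_{\gamma_j'}-R_{\gamma_j}|\,dv_{\gamma_j}\to0$. Let $x_j\colon\R^3\to\R^3$ be the harmonic map given by Theorem \ref{bkks} for $\gamma_j'$. It is proper, and it is a diffeomorphism near infinity. Let $k_j$ be the Gram matrix of the gradients of its components, minus the identity. Then
\[
\int_{\{|k_j|<1/2\}}\big(|\nabla k_j|^2+R_{\gamma_j'}\big)\leq Ca_j'.
\]

Choose $\eta_j\to0$ with $a_j'/\eta_j^2\to0$. Let $\chi_j$ be the piecewise linear function of $|k_j|$ that equals $1$ for $|k_j|\leq\eta_j/2$ and $0$ for $|k_j|\geq\eta_j$. The Sobolev inequality, applied to $\min(|k_j|,\frac12)$, gives $\Vol\{\chi_j<1\}\leq C(a_j'/\eta_j^2)^3$. Therefore
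\[
\Vol\{\chi_j<1\}+\int|\nabla\chi_j|^2+\int|\nabla\chi_j|\to0 .
\]
On the support of $\chi_j$, the map $x_j$ is a local diffeomorphism whose distortion tends to $1$.

On Euclidean space, define the locally Lipschitz functions
\[
\mu_j(y)=\sum_{x_j(p)=y}\chi_j(p),\qquad W_j(y)=\max_{x_j(p)=y}\chi_j(p)\big(\psi_j(p)-1\big).
\]
We have $\mu_j=1$ near infinity and $\int|\nabla\mu_j|\to0$, so $\mu_j-1\to0$ in $L^{3/2}$. The set $x_j(\{0<\chi_j<1\})$ has volume tending to zero, and outside it $\mu_j$ is an integer. Let $Y_j$ be the set of points outside it where $\mu_j=1$. Then $\int_{\R^3\setminus Y_j}(1+\mu_j)\to0$.

Let $Z_j$ be the complement of $\{\chi_j=1\}\cap x_j^{-1}(Y_j)$. Then $\Vol(Z_j)\to0$, the map $x_j\colon Z_j^c\to Y_j$ is bijective, and $\psi_j=1+W_j\circ x_j$ on $Z_j^c$.

\textit{Conclusion.} It follows that the symmetric decreasing rearrangements of $W_j$ converge to $\psi_*-1$ almost everywhere. By \eqref{energy}, the boundedness of $\psi_j$, and the area formula,
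\[
\limsup\|\nabla W_j\|_2\leq\|\nabla\psi_*\|_2 .
\]
The P\'olya--Szeg\H{o} inequality and weak lower semicontinuity now show that the hypotheses of Theorem \ref{bg} hold. After translating $x_j$, we therefore have $W_j\to\psi_*-1$ in $L^6$.

Enlarging $Z_j$ by sets whose volume tends to zero, we get $\psi_j-\psi_*\circ x_j\to0$ uniformly on $Z_j^c$. Since $g_j=\psi_j^4\gamma_j$, this gives the required estimate for the metric. Together with \eqref{dens}, it also gives the one for the density. The last estimate follows from
\[
(R_{g_j}-16\pi\varrho_j)\,dv_{g_j}=\psi_j^2R_{\gamma_j}\,dv_{\gamma_j}
\]
and the bound on the integral of $R_{\gamma_j'}$ above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
(i) By Lemma \ref{cont}, we have $\sup|F-F_*|\leq\delta_0/2$ if $\delta$ is small. Suppose that $\cM\leq M_*$. Then $a=\cM-F(\infty)\leq\delta_0/2$, and Proposition \ref{sym} gives
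\[
N_*+ca\leq\cB(\cM)\leq\cB(M_*)=N_* .
\]
Hence $\cM=M_*$ and $a=0$. By the rigidity statement in the positive mass theorem, which holds for $W^{2,p}$ metrics \cite{Bartnik}, $\gamma$ is Euclidean.

Apply the proof of Proposition \ref{compact} to a constant sequence. It shows that $\psi$ has the same distribution function and the same Dirichlet energy as $\psi_*$. By Theorem \ref{bg}, $\psi$ is a translate of $\psi_*$. So $g$ is isometric to $g_*$, and the isometry takes $\varrho=R_g/16\pi$ to $\varrho_*$.

(ii) Let $r_*$ be the radius of the star. For spherical configurations with $R_g=16\pi\varrho$, we have $\cN=\int L(r,m,m')\,dr$, where
\[
L=4\pi r^2\,\n\Big(\frac{m'}{4\pi r^2}\Big)\Big(1-\frac{2m}r\Big)^{-1/2}.
\]
Along a static star, $\partial L/\partial m'=e^{-h}/b$ in the interior, and \eqref{tov} gives the Euler--Lagrange equation. So $\partial_\kappa m(\cdot,\kappa_*)$ is a Jacobi field on $(0,r_*)$. It is positive and $O(r^3)$ near $0$, and it is negative at $r_*$. Hence it has a zero $r_2\in(0,r_*)$, which is simple, as in Lemma \ref{jacobi}.

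Cut this Jacobi field off at $r_2$. The second variation of $\cN$ vanishes on the resulting function. Because of the corner at $r_2$, that function is not in the kernel of the second variation, which is therefore indefinite. By approximation, the second variation is positive on some smooth function with compact support in $(0,r_*)$.

We thus obtain configurations arbitrarily near the star with $\cM=M_*$ and $\cN>N_*$. Finally, subtract from $m$ a sufficiently small multiple of a smooth function that equals $0$ near $r=0$ and $1$ for $r\geq r_*/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Proposition \ref{compact}, we can choose $\delta$ so that every configuration in $\cD_\Lambda$ with
\[
d\leq\delta_0,\qquad\cM\leq M_*+\delta,\qquad\cN\geq N_*-\delta
\]
has $d\leq\delta_0/2$ and is $\eps$-close to the star. Since $a=\cM-F(\infty)$, Lemma \ref{cont} shows that $d$ is continuous along the path. It also shows that $d\leq\delta_0$ at $t=0$ if $\delta$ is small. As $d$ takes no value in $(\delta_0/2,\delta_0]$, it remains at most $\delta_0/2$.
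\end{proof}

The two corollaries follow by choosing $\varrho$ suitably.

\begin{proof}[Proof of Corollary \ref{euler}]
On a maximal slice, the Hamiltonian constraint reads
\[
R_g=|K|^2+16\pi\big(\rho+(\rho+P)(\Gamma^2-1)\big).
\]
Let $\mathfrak e$ be the inverse function of $\n$. Then $n\mathfrak e'(n)=\rho+P$ and $n\mathfrak e''/\mathfrak e'=dP/d\rho\leq1$. So $\mathfrak e'(tn)\leq t\mathfrak e'(n)$ for $t\geq1$. Integrating over $t\in[1,\Gamma]$, we get
\[
\varrho=\mathfrak e(n\Gamma)\leq\rho+\tfrac12(\rho+P)(\Gamma^2-1).
\]
Hence $R_g-16\pi\varrho\geq|K|^2+8\pi(\rho+P)(\Gamma^2-1)$. Since $\n$ is Lipschitz, the conserved quantity $\cN$ tends to $N_*$ as $\delta\to0$. Theorem \ref{main2} now applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{vlasov}]
The function $Q(f)=f-\int_0^f\Theta^{-1}$ is strictly concave. For fixed $h$ and $p$, the maximum of $e^hQ(f)-\langle p\rangle f$ over $f\geq0$ is attained at $f_h=\Theta(1-e^{-h}\langle p\rangle)$. Define
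\[
P(h)=\int_{\R^3}\big(e^hQ(f_h)-\langle p\rangle f_h\big)\,dp .
\]
Integration by parts shows that this is the kinetic pressure of $f_h$. Differentiating gives $n(h)=\int Q(f_h)\,dp$ and $\rho(h)=\int\langle p\rangle f_h\,dp$. Rescaling $p$ by $\sqrt h$ shows that our assumptions on $P$ hold with $q=k+\frac32$, where $k=1$ for the King model.

For a distribution $f$, put $\mathcal E=\int\langle p\rangle f\,dp$ and $\mathcal Q=\int Q(f)\,dp$. Then $e^h\mathcal Q\leq\mathcal E+P(h)$ for every $h$, so $\mathcal Q\leq\n(\mathcal E)$. Define $\varrho$ by $\n(\varrho)=\mathcal Q_+$. We get $\varrho\leq\mathcal E$, and hence $R_g\geq16\pi\mathcal E\geq16\pi\varrho$ on maximal slices. Moreover,
\[
\iint Q(f)\leq\cN\leq\iint f .
\]
Both outer terms are conserved, and the left one tends to $N_*$ as $\delta\to0$. So Theorem \ref{main2}, with a larger $\Lambda$, gives the first assertion.

For the second, let $\delta\to0$. All limits below are uniform in $t$. We have $\mathcal E-\varrho\to0$ and $\varrho-\varrho_*\circ x\to0$ in $L^1(Z^c)$. Also $\int\mathcal Q_-=\cN-\iint Q(f)\to0$, by Proposition \ref{compact}. With $h=h_*\circ x$, it follows that
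\[
\int_{Z^c}\int\Big[\big(e^hQ(f_h)-\langle p\rangle f_h\big)-\big(e^hQ(f)-\langle p\rangle f\big)\Big]dp\,dv_g
=\int_{Z^c}\big(\mathcal E+P(h)-e^h\mathcal Q\big)\,dv_g\to0 .
\]
The square bracket is a nonnegative, strictly convex function of $f$ that vanishes at $f_h$. So $f-f_h\to0$ in $L^1$ on the part of the domain where $|x|+|p|\leq C$. If $C$ is large, then elsewhere $f_h=0$ and the bracket is at least $(\langle p\rangle-e^h)f\geq cf$. Finally, the set $Z$ contributes at most $C\Vol_g(Z)$ to the integral of $|f-f_h|$.
\end{proof}

\end{document}
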